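\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathscr E}
\newcommand{\LL}{\mathscr L}
\newcommand{\YY}{\mathscr Y}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\wt}{\widetilde}
\newcommand{\bslash}{\smallsetminus}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prym}{Prym}

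\begin{document}

\title{The stable birational type of quadric surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a very general complex plane curve of even degree at least $8$, and let $Q\to\P^2$ be a quadric surface bundle with discriminant $D$ and nontrivial Clifford class $\beta$. We prove that the stable birational type of the fourfold $Q$ determines the pair $(D,\beta)$, among all bundles with smooth discriminant of at most the same degree. The bound $8$ is sharp. The main step is to show that $Q$ has no integral cohomological decomposition of the diagonal. For this we use two successive degenerations, linked by a congruence between Prym varieties. As applications, a very general intersection of three quadrics in $\P^7$ is determined up to isomorphism by its stable birational type, and neither these fourfolds nor very general quartic fourfolds are stably birational to a variety of smaller dimension.
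\end{abstract}

\maketitle

\section*{Introduction}

A quadratic form $q:\EE\to\LL$ of rank 4 on the complex projective plane defines a quadric surface bundle $\pi:Q\to\P^2$. Unless stated otherwise, we assume that its discriminant curve $D$ is smooth. The even Clifford algebra of $q$ then defines a class $\beta\in\Br(T)[2]$ on the double plane $T$ branched along $D$. By the work of Auel, Parimala, and Suresh \cite{APS}, every class in $\Br(T)[2]$ arises in this way, and the pair $(D,\beta)$ classifies $Q$ up to birational equivalence over $\P^2$. Cubic fourfolds containing a plane give examples with $\deg D=6$, and intersections of three quadrics in $\P^7$ give examples with $\deg D=8$.

In this paper we show that $(D,\beta)$ can be recovered without the map to $\P^2$. It is determined by the function field of $Q$, even after adjoining any number of variables.

\begin{theoremintro}\label{thm:main}
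Let $Q$ be a quadric surface bundle whose discriminant $D$ is a very general plane curve of degree $2d\geq8$, and whose Clifford class $\beta$ is nonzero. Let $Q'$ be any quadric surface bundle with smooth discriminant $D'$ of degree at most $2d$ and Clifford class $\beta'$. The following are equivalent:
\begin{enumerate}
\item a projective transformation carries $(D,\beta)$ to $(D',\beta')$;
\item $Q$ and $Q'$ are birational;
\item $Q$ and $Q'$ are stably birational;
\item for some $n$ there is a dominant rational map $Q'\times\P^n\dashrightarrow Q\times\P^n$ of odd degree.
\end{enumerate}
\end{theoremintro}

The conditions on $\beta$ and on $d$ are both necessary. The fourfold $Q$ is rational if $\beta=0$, and also if $D$ is a general sextic and $\beta$ comes from an even theta characteristic \cite[Cor.~4.11]{BKK}.

Theorem~\ref{thm:main} rests on a parity statement for the transcendental lattice $H^4_\tr(Q)$.

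\begin{theoremintro}\label{thm:parity}
Let $Q$ be as in Theorem~\ref{thm:main}. Every $4$-cycle on $Q\times Q$ whose support does not dominate the first factor acts on $H^4_\tr(Q)$ as multiplication by an even integer. In particular, $Q$ has no integral cohomological decomposition of the diagonal.
\end{theoremintro}

It follows that $H^4_\tr(Q)$ is, locally at 2, a direct summand of $H^4_\tr(Y)$ for every smooth projective variety $Y$ stably birational to $Q$. In particular, $Q$ is not stably birational to any variety of dimension at most 3. This lattice is the kernel of $\beta$ on $H^2_\tr(T)$ (see \S\ref{sec:simple}), and it determines $D$ by a variational Torelli argument (see \S\ref{sec:torelli}).

Most of the work goes into Theorem~\ref{thm:parity}. The Brauer classes that obstruct stable rationality on degenerations of $Q$ lie in $H^3$, while $Q$ has no odd cohomology. We pass between degrees 3 and 4 in two steps. First, let an octic $D$ degenerate to a double cubic plus a conic. The Jacobian of a curve of genus 7 then appears, with two Prym factors $A$ and $A'$ of dimension 3 (see \S\ref{sec:double}). The limit Hodge structure of $Q$ contains $A'$. The factor $A$ is absent from it, but occurs in $H^3(X)$, where $X$ is the main component of the limit. The factors are glued along 2-torsion, so a correspondence acts on all of them with the same parity. Second, we degenerate $X$ to the example of Hassett, Pirutka, and Tschinkel \cite{HPT}, whose Brauer class determines the parity on $H^3(X)$. The necessary facts on correspondences are proved in \S\ref{sec:corr}, and both theorems in \S\ref{sec:proof}.

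We give two applications in \S\ref{sec:fano}. A smooth intersection of three quadrics in $\P^7$ that is stably birational to a very general one is isomorphic to it. Also, very general quartic and quintic fourfolds, and very general quartic, sextic, and octic double fourfolds, have no cohomological decomposition of the diagonal. These are the cases left undecided in \cite[\S2]{V26}.

The stable irrationality of very general quadric surface bundles is due to Hassett, Pirutka, and Tschinkel \cite{HPT,HPT3} and Schreieder \cite{Sch}, building on the specialization method of Voisin \cite{V15}. These works exclude a decomposition of the diagonal in the Chow group. That does not in general exclude a cohomological one, as Ottem \cite{Ott} has shown. Shinder \cite{Shi} began the study of how stable birational types vary in families. The closest precedent for Theorem~\ref{thm:main} is the recent paper \cite{V26} of Voisin, which proves the analogous statement for cubic threefolds, quartic threefolds, and sextic double solids. Her results in dimension 4 are conditional on the absence of a cohomological decomposition. Our deduction of Theorem~\ref{thm:main} from Theorem~\ref{thm:parity} follows her strategy, keeping track of the lattice at 2 in order to recover $\beta$.

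Our method does not reach the two remaining families with sextic discriminant, namely cubic fourfolds containing a plane and Verra fourfolds. Their very general members are irrational \cite{Gue,Sin}, and we do not decide whether they are stably rational.

\section{Simple degeneration over the plane}\label{sec:simple}

We work over $\C$. For a smooth projective variety $Y$, let $H^{2k}_\tr(Y)$ be the smallest saturated sub-Hodge structure of $H^{2k}(Y,\Z)/\mathrm{torsion}$ whose quotient has type $(k,k)$. Morphisms of Hodge structures preserve these sublattices. In the middle degree of a surface, or of a rationally connected fourfold, this lattice is the orthogonal complement of the algebraic classes \cite{CM}.

Let $q:\EE\to\LL$ be a form of rank 4 on $\P^2$ with smooth discriminant $D$, of degree $2d$ and genus $g$. The fourfold $Q$ is smooth and rationally connected, and its fibers over $D$ are cones over smooth conics. The double plane $f:T\to\P^2$ is simply connected with $b_2(T)=2g+2$, and
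\[
\Br(T)[2]=\Hom\bigl(H^2_\tr(T),\Z/2\bigr).
\]
The lines in the fibers of $\pi$ form a smooth conic bundle $P\to T$ with Brauer class $\beta$, see \cite[\S5]{HVV}. The next statement goes back to Voisin \cite{V86} for cubic fourfolds and to Laszlo \cite{Las} for nets of quadrics.

\begin{prop}\label{prop:lattice}
Up to a Tate twist, the integral Hodge structure $H^4_\tr(Q)$ is isomorphic to the kernel of $\beta:H^2_\tr(T)\to\Z/2$.
\end{prop}

\begin{proof}
The universal line defines a morphism of Hodge structures $\Phi:H^4(Q,\Z)\to H^2(P,\Z)$. It is defined over $\P^2$, so it respects the Leray filtrations. The fibers of $\pi$ have no odd cohomology, $R^4\pi_*\Z=\Z$, and taking degrees on lines identifies $R^2\pi_*\Z$ with $f_*\Z$. The Leray spectral sequence therefore degenerates, and $H^4(Q,\Z)$ has graded pieces $H^4(\P^2,\Z)$, $H^2(T,\Z)$, and $\Z$. The graded pieces of $H^2(P,\Z)$ are $H^2(T,\Z)$ and $\Z$. A point of a smooth quadric lies on one line of each ruling, so $\Phi$ is an isomorphism on the last two pieces. Thus $\Phi$ is surjective, with kernel generated by the class of a fiber.

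Since $H^3(T,\Z)=0$, the bundle $P$ is the projectivization of a topological vector bundle of rank 2. Its first Chern class $b$ reduces to a lift of $\beta$ in $H^2(T,\Z/2)$. We have $H^2(P,\Z)=H^2(T,\Z)\oplus\Z\xi$, where $2\xi+b=-K_{P/T}$ is algebraic. The quotient of $H^2(P,\Z)$ by its Hodge classes is therefore $H^2_\tr(T)^\vee+\Z\,b/2$, which is dual to $\ker\beta$. Through $\Phi$ it is also the quotient of $H^4(Q,\Z)$ by its Hodge classes, which is dual to $H^4_\tr(Q)$.
\end{proof}

The cokernel of $\EE\to\EE^\vee\otimes\LL$ is a line bundle $\eta$ on $D$ with $\eta^2\cong\LL(D)|_D$. Twisting by a power of $\OO(1)$, we normalize it so that $\eta^2\cong\OO_D$ or $\eta^2\cong\omega_D=\OO_D(2d-3)$. There are $2^{2g+1}$ such line bundles. Fix an affine plane $\A^2\subset\P^2$, and trivialize $\LL$ on it. Then $\eta$ defines an \'etale double cover $\chi_\eta$ of $D\cap\A^2$. For the following lemma, compare \cite{IOOV}.

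\begin{lemma}\label{lem:eta}
The Clifford invariant of $q$ in $\Br(\C(\P^2))$ is the unique class that is unramified on $\A^2\bslash D$ and has residue $\chi_\eta$ along $D$. Hence $\beta$ depends only on $(D,\eta)$, and vanishes if $\eta$ is trivial. If $T$ has Picard number one, then $\beta$ determines $\eta$.
\end{lemma}

\begin{proof}
Let $F$ be an equation of $D$. At the generic point of $D$ we have $q\cong\langle a_1,a_2,a_3,a_1a_2a_3F\rangle$ with units $a_i$, so the residue is $a_1a_2a_3$. The adjugate of $q$ identifies this minor with the square of a rational section of $\eta$. Uniqueness holds because $\Br(\A^2)=0$, and $\beta$ is the pullback of the Clifford invariant to $T$. If $T$ has Picard number one, then $\Br(T)[2]$ has $2^{2g+1}$ elements. All of them occur by \cite[Thm.~1 and \S6]{APS}, so $\eta\mapsto\beta$ is a bijection.
\end{proof}

A \emph{type} is a quadruple $(d_1,\dots,d_4)$ of nonnegative integers of the same parity, taken up to order. A bundle of this type is given by a symmetric matrix of forms of degrees $(d_i+d_j)/2$, as in \cite{Sch}. By Bertini's theorem, a general one has smooth discriminant of degree $\sum d_i$. We call
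\[
(0,2,2,4),\qquad(1,1,1,5),\qquad(1,1,3,3)
\]
the \emph{basic} types. A type is \emph{admissible} if it is obtained from a basic type by adding nonnegative even integers to the entries.

\begin{lemma}\label{lem:components}
Let $2d\geq8$. The space of pairs $(D,\eta)$ with $\eta$ nontrivial has three irreducible components. Each contains the pairs attached to the bundles of some admissible type.
\end{lemma}

\begin{proof}
The monodromy group of plane curves of even degree is the full symplectic group \cite{Bea86}. It acts transitively on nonzero points of order 2, on even theta characteristics, and on odd theta characteristics. This gives three components.

For a bundle of a given type, $h^0(\eta)$ can be read off from the resolution of $\eta$ by sums of line bundles. For the type $(0,2,2,2d-4)$ we get $\eta^2\cong\OO_D$ and $h^0(\eta)=0$. If $d_i=2e_i+1$, then $\eta$ is the theta characteristic with resolution $\bigoplus\OO(-e_i-2)\to\bigoplus\OO(e_i-1)$, and $h^0(\eta)=\sum e_i(e_i+1)/2$. For $2d=8$, the two odd basic types give opposite parities. For $2d\geq10$, so do $(1,3,3,2d-7)$ and $(1,1,5,2d-7)$.
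\end{proof}

\section{Double planes up to isogeny}\label{sec:torelli}

We need a generic Torelli theorem with rational coefficients. The proof is an instance of Donagi's method \cite{Don}, and we include it to cover all degrees at once.

\begin{prop}\label{prop:isogeny}
Let $D$ be very general of degree $2d\geq8$.
\begin{enumerate}
\item The surface $T$ has Picard number one, and every Hodge endomorphism of $H^2_\tr(T)$ is a scalar.
\item Let $T'$ be a double plane branched along a smooth curve $D'$ of degree $2d$. If the rational Hodge structures $H^2(T,\Q)_{\mathrm{prim}}$ and $H^2(T',\Q)_{\mathrm{prim}}$ are isomorphic, then $D$ and $D'$ are projectively equivalent.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S=\C[x_1,x_2,x_3]$, let $J$ be the Jacobian ideal of an equation $F$ of $D$, and let $R=S/J$. The Hodge pieces of the primitive cohomology of $T$ are $R_{d-3}$, $R_{3d-3}$, and $R_{5d-3}$, see \cite{Ste}. The tangent space $R_{2d}$ to the moduli space acts on them by multiplication. By Macaulay's theorem, an element of $R_k$ that is killed by $S_l$ vanishes if $k+l\leq6d-6$.

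As $D$ is very general, Hodge classes and Hodge endomorphisms deform with it. A primitive Hodge class is then killed by $R_{2d}$, so it is zero. A Hodge endomorphism $\varphi$ commutes with $R_{2d}$. For $a,b\in S_{d-3}$ and $s\in S_{d+3}$, this gives $\varphi(a)bs=\varphi(abs)=\varphi(b)as$. Hence $\varphi(a)b=\varphi(b)a$ in $R_{2d-6}=S_{2d-6}$. Thus $\varphi$ is a scalar on $R_{d-3}$, which generates the other two pieces. This proves (1).

Let $\varphi$ be an isomorphism as in (2). By (1), it preserves the intersection forms up to a scalar. The triples $(F,F',\varphi)$ form a countable union of algebraic varieties \cite{CDK}, and any component through our triple dominates the space of equations $F$. Projective equivalence of smooth curves is a closed condition, so we may pass to a general point of this component. We then obtain a linear map $\theta:R_{2d}\to R'_{2d}$ with $\varphi(ua)=\theta(u)\varphi(a)$. It is injective by Macaulay's theorem, hence bijective.

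Acting twice and pairing gives a map $\Sym^2R_{d-3}\to(\Sym^2R_{2d})^\vee$. Its kernel is the kernel of the multiplication $\Sym^2S_{d-3}\to S_{2d-6}$. These quadrics cut out the Veronese image of $\P^2$, which is the whole space if $d=4$. After a change of coordinates, we may therefore assume that $\varphi$ is the identity on $S_{d-3}$. Regard $\theta$ as a map on $S_{2d}$. For $a\in S_{d-3}$, the product $a\theta(u)$ depends only on $au$. By Macaulay's theorem again,
\[
x_i\,\theta(x_js)=x_j\,\theta(x_is)\qquad\text{for all }s\in S_{2d-1}.
\]
As $R'$ is a complete intersection of three forms of degree $2d-1$, the Koszul complex $0\to R'_{k-1}\to(R'_k)^3\to(R'_{k+1})^3$ is exact for $k<4d-4$. So $\theta(x_is)=x_i\theta_1(s)$ for a linear map $\theta_1:S_{2d-1}\to R'_{2d-1}$, which satisfies the same relations. Descending to degree zero, we find that $\theta$ is a nonzero multiple of the quotient map $S_{2d}\to R'_{2d}$. Thus $J_{2d}=J'_{2d}$, hence $J=J'$, and we conclude by \cite[Prop.~1.1]{Don}.
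\end{proof}

\section{Correspondences in degenerating families}\label{sec:corr}

All cycles and correspondences have integer coefficients.

\begin{defin}
Let $X$ be a smooth projective fourfold. A cycle $W\in\mathrm{CH}_4(X\times X)$ is \emph{negligible} if it is supported on $Z\times X$ for a proper closed subset $Z\subset X$. If $X$ is rationally connected, we call it \emph{$2$-decomposable} if some negligible cycle acts on $H^4_\tr(X)$ as multiplication by an odd integer.
\end{defin}

A cohomological decomposition $[\Delta_X]=[X\times x]+[W]$, with $W$ negligible, makes $X$ 2-decomposable. The properties of correspondences that we consider can be expressed in \'etale cohomology, so they are invariant under field isomorphisms. We may therefore identify a very general member of a family with the geometric generic fiber over a curve through a very general point of the base.

In this section $\YY\to B$ is a flat projective family of fourfolds over a smooth curve, smooth away from a point $0\in B$. We write $Y$ for the fiber over $0$ and $Y_t$ for a very general fiber near it. Topological statements about $\YY$ refer to the preimage of a small disc, which retracts onto $Y$.

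\begin{lemma}\label{lem:specialize}
Let $X$ be a smooth projective rationally connected fourfold. Let $Z\subset X$ be a divisor whose components have desingularizations without holomorphic $2$-forms. Suppose that $U=X\bslash Z$ is isomorphic to an open subscheme of $Y$. If the geometric generic fiber of $\YY$ is $2$-decomposable, then so is $X$.
\end{lemma}

\begin{proof}
Let $x\in H^4_\tr(X)\otimes\Q$. On a desingularization $\wt Z$ of $Z$, every class of degree 2 is algebraic, so $x|_{\wt Z}=0$ by Poincar\'e duality. Then $x|_Z=0$ by \cite[Prop.~8.2.7]{Del}. Lift $x$ to $H^4_c(U,\Q)$, extend it by zero to $Y$, and transport it to a class $x_t\in H^4(Y_t,\Q)$.

A cycle $W$ on $Y_t$ specializes to a cycle on $Y$. Restrict this cycle to $U$, and let $W'$ be its closure in $X$. Since our class has compact support in $U$, we have $\langle x_t,W\rangle=\langle x,W'\rangle=0$. So $x_t$ is transcendental. The same construction for a cycle $W$ on $Y_t\times Y_t$ gives
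\[
\langle x_t\boxtimes y_t,W\rangle=\langle x\boxtimes y,W'\rangle
\]
for all transcendental $x,y$. For the diagonal, this says that $x_t\cdot y_t=x\cdot y$. Hence if $W$ acts by $m$ on $H^4_\tr(Y_t)$, then $W'$ acts by $m$ on $H^4_\tr(X)$. If $W$ is negligible then so is $W'$, because a threefold in $Y_t$ specializes to a threefold in $Y$.
\end{proof}

The hypothesis on $Z$ holds when $X$ is a quadric surface bundle and $Z$ is the preimage of a curve in $\P^2$.

Now assume that $\YY$ is semistable, with $Y=\bigcup Y_i$ and strata $Y_I=\bigcap_{i\in I}Y_i$. Consider the Mayer--Vietoris complex
\[
C_p=\bigoplus_{|I|=p+1}H_3(Y_I,\Q),\qquad\text{for which}\qquad H_1(C_\bullet)=\mathrm{Gr}^W_{-3}H_4(Y,\Q).
\]
An irreducible $4$-cycle $W$ on the self-product of the generic fiber has a projective model $\ZZ\to B$ with morphisms $a,b:\ZZ\to\YY$ extending the two projections. We choose $\ZZ$ smooth, with special fiber supported on a simple normal crossing divisor $\bigcup Z_l$, and write $a^*Y_i=\sum a_{il}Z_l$. If $W$ does not dominate the first factor, then $a(Z_l)$ has dimension at most 3 for every $l$.

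The next lemma is an integral variant of T.~Saito's construction \cite{Sai} of the action of correspondences on the weight spectral sequence.

\begin{lemma}\label{lem:chain}
Suppose that $Y_t$ is rationally connected, and that a negligible cycle $W$ defined over $\C(B)$ acts on $H^4_\tr(Y_t)$ by $m$. Then there is an endomorphism $v_\bullet$ of the complex $C_\bullet$ such that:
\begin{enumerate}
\item its matrix entries are induced by correspondences between the strata;
\item the diagonal entries of $v_0$ are induced by negligible cycles;
\item it acts on $H_1(C_\bullet)$ by $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each component of $W$ defines an endomorphism $b_*a^*$ of $H_k(Y)=H^{10-k}_Y(\YY)$. Their sum, with multiplicities, is compatible with $W_*$ under the map $H_k(Y_t)\to H_k(Y)$.

Choose for each $Z_l$ a component of $Y$ containing $b(Z_l)$. This gives a map of Mayer--Vietoris spectral sequences inducing $b_*$, whose entries are pushforwards between strata, up to sign. For $a^*$, let $j$ be the inclusion of $\YY\bslash Y$. Under Poincar\'e duality on the strata, the Mayer--Vietoris spectral sequence is the spectral sequence of the local cohomology sheaves
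\[
\mathscr H^{p+2}_Y(\Z)=R^{p+1}j_*\Z={\textstyle\bigwedge}^{p+1}R^1j_*\Z=\bigoplus_{|I|=p+1}\Z_{Y_I}.
\]
This is functorial for $a$. The entries of the resulting map are the pullbacks along $Z_L\to Y_I$, for $|L|=|I|$, multiplied by the corresponding minors of the matrix $(a_{il})$. Composing and summing, we obtain $v_\bullet$ satisfying (1). Property (2) holds because no $Z_l$ dominates a component of $Y$ through $a$.

By the Clemens--Schmid sequence \cite{Cle}, the map $H_4(Y_t,\Q)\to\mathrm{Gr}^W_{-3}H_4(Y,\Q)$ is surjective. It kills algebraic classes, since they specialize to classes of weight $-4$. So it is surjective on transcendental classes, which gives (3).
\end{proof}

The last lemma plays the role that the nodal specialization theorem of \cite{V15} plays for threefolds. It needs no explicit resolution of the special fiber.

\begin{lemma}\label{lem:torsion}
Suppose that $Y_t$ is rationally connected, that $H^3(Y_t,\Z)$ is torsion-free, and that $H^2(Y_t,\Z)$ is generated by divisors defined over $\C(B)$. Suppose that a class $x\in H^3(Y,\Z)$ restricts to a class of order $2$ on one component of $Y$, and to zero on the others. Then every negligible cycle $W$ defined over $\C(B)$ acts on $H^3(Y_t,\Z)$ with even determinant.
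\end{lemma}

\begin{proof}
We first check that $H^3(Y,\Z)=H^3(\YY,\Z)$ is torsion-free. Let $\YY^*=\YY\bslash Y$. By the Wang sequence, $H^2(\YY^*,\Z)=H^2(Y_t,\Z)$ and $H^3(\YY^*,\Z)$ is torsion-free. Divisors extend to $\YY$, so we have an exact sequence
\[
0\to H^3_Y(\YY,\Z)\to H^3(\YY,\Z)\to H^3(\YY^*,\Z).
\]
The first term is an extension of a subgroup of $\bigoplus H^0(Y_i\cap Y_j,\Z)$ by $\bigoplus H^1(Y_i,\Z)$, so it is torsion-free too.

Let $\Lambda\subset H^3(Y,\Z)$ be the lattice of classes whose restrictions to all components are torsion. Then $\Lambda\otimes\Q=W_2H^3(Y,\Q)$, so $\Lambda$ embeds in $H^3(Y_t,\Z)$ by the Clemens--Schmid sequence. Each component of $W$ acts on $H^3(\YY,\Z)$ by $a_*b^*$, compatibly with its action on $Y_t$. For $y\in\Lambda$ we have
\[
(a_*b^*y)|_{Y_i}=\sum_l a_{il}\,(a|_{Z_l})_*\bigl((b^*y)|_{Z_l}\bigr).
\]
The classes $(b^*y)|_{Z_l}$ are torsion. After blowing up $Z_l$, the map $a|_{Z_l}$ factors through a smooth projective variety $V$ of dimension $4-c$ with $c\geq1$. The pushforward then factors through $H^{3-2c}(V,\Z)$, which has no torsion. So the sum vanishes.

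Thus $W^*$ maps $\Lambda$ to itself, and its image restricts to zero on all components. No odd multiple of $x$ lies in this image. Hence $W^*$ has even determinant on $\Lambda$, and therefore on $H^3(Y_t,\Z)$.
\end{proof}

\section{Discriminants with a double cubic}\label{sec:double}

Let $M=(m_{ij})$ be a symmetric $3\times3$ matrix of linear forms on $\P^2$, and let $r$ be a linear form. Put
\[
\ell_2=m_{22},\qquad\ell_3=m_{33},\qquad c=\det M,\qquad n=r^2-\ell_2\ell_3,
\]
and let $C$ and $N$ be the cubic $c=0$ and the conic $n=0$. The form
\[
\phi=M\perp\langle cn\rangle,
\]
with basis $e_1,\dots,e_4$, has type $(1,1,1,5)$ and determinant $c^2n$.

The generic quadric of $\phi$ also has models of the other two basic types. Put
\[
e=e_4+r\,(m_{23}e_1-m_{13}e_2-m_{12}e_3).
\]
Expanding gives
\[
\phi(e_2,e)=-rm_{13}\ell_2,\qquad\phi(e_3,e)=-rm_{12}\ell_3,\qquad\phi(e,e)=\ell_2\ell_3(r^2m_{11}-c).
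\]
It follows that the Gram matrix of $\ell_3\phi$ in the basis $e_1,\ e_2,\ e_3/\ell_3,\ e/\ell_3$ is polynomial, of type $(2,2,0,4)$. Likewise, the Gram matrix of $\ell_2\ell_3\phi$ in the basis $e_1,\ e_2/\ell_2,\ e_3/\ell_3,\ e/(\ell_2\ell_3)$ is polynomial, of type $(3,1,1,3)$. Both have determinant $c^2n$.

Let $q_0$ be any one of these three matrices, and let $Q_0\to\P^2$ be the singular quadric bundle it defines. We take $(M,r)$ very general. Then $C$ and $N$ are smooth and transversal, and $\ell_2\ell_3$ does not vanish on $C\cap N$.

The form $q_0$ has corank exactly 2 along $C$. Indeed, this holds for $\phi$, and $q_0$ is locally similar to $\phi$ where $\ell_2\ell_3\neq0$. At the remaining points of $C$ the corank is at least 2 by semicontinuity, and at most 2 because the determinant has multiplicity 2. Near a point of $C$ we may split off a regular binary form. Its complement is $c$ times a binary form whose determinant is $n$ up to a unit. So $Q_0$ has local analytic equation
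\begin{equation}\label{eq:local}
y_1y_2+c\,(y_3^2-ny_4^2)=0.
\end{equation}

The singular locus of $Q_0$ is therefore a smooth curve $\Gamma$, a double cover of $C$ branched at the six points of $C\cap N$. With $y_4=1$ and $z=y_3^2-n$, the transversal singularity is the node $y_1y_2+cz=0$. Let $X$ be the blow-up of $Q_0$ along $\Gamma$. It is a smooth rationally connected fourfold, and its exceptional divisor $i:E\to X$ is a bundle of smooth quadric surfaces over $\Gamma$.

The planes in the fibers of $Q_0$ over $C$ form an \'etale double cover $\wt C\to C$. It corresponds to the nontrivial point $\chi$ of order 2 defined by the cokernel of $M$. The rulings of $E$ are distinguished by the lines $c=y_1=0$ and $c=y_2=0$, so they are parametrized by $\wt\Gamma=\Gamma\times_C\wt C$. This identifies $H_3(E,\Z)$ with $H_1(\wt\Gamma,\Z)$.

The cover $\wt\Gamma\to C$ has group $(\Z/2)^2$. Its third intermediate curve $\Gamma'$ is also branched along $C\cap N$. The two covers $\Gamma$ and $\Gamma'$ correspond to the square roots $\OO_C(1)\otimes\chi$ and $\OO_C(1)$ of the branch divisor. The Jacobian $J(\wt\Gamma)$ is isogenous to $C\times A\times A'$, where
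\[
A=\Prym(\Gamma/C),\qquad A'=\Prym(\Gamma'/C).
\]

\begin{lemma}\label{lem:prym}
The abelian varieties $C$, $A$, $A'$ are pairwise nonisogenous, and each has endomorphism ring $\Z$. An endomorphism of $J(\wt\Gamma)$ acts on them by three integers of the same parity.
\end{lemma}

\begin{proof}
A general triple $(C,\chi,N)$ arises from some $(M,r)$. Indeed, $(C,\chi)$ has a symmetric determinantal representation $M$. The map sending a vector $y$ to the linear form $M(y,y)$ is surjective, so we can choose a basis in which $\ell_2$ and $\ell_3$ are tangent to $N$. Then $N$ has an equation $r^2-\ell_2\ell_3$. Consequently each of $\Gamma$ and $\Gamma'$ is a very general double cover of an elliptic curve with six branch points. The Prym map on these covers is birational onto a moduli space of polarized abelian threefolds \cite{MN}. This gives the endomorphism rings.

Let $N$ tend to a conic tangent to $C$ along a general divisor in $|\OO_C(1)\otimes\chi|$. Then $\Gamma$ degenerates to two copies of $C$ meeting in three points, and $\Gamma'$ to an irreducible curve with three nodes. The limits of $A$ and $A'$ have toric ranks 2 and 3, so $A$ and $A'$ are not isogenous.

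An endomorphism $u$ thus acts on the factors by integers $m_1,m_2,m_3$. Suppose that $m_1$ differs in parity from both of the others, in some ordering. Then the projector
\[
\frac{(u-m_2)(u-m_3)}{(m_1-m_2)(m_1-m_3)}
\]
is integral at 2. The factors are mutually orthogonal, so the saturated sublattice of $H_1(\wt\Gamma,\Z)$ belonging to the first factor is unimodular at 2. But the intersection form is divisible by 2 on all three sublattices. Those of $A$ and $A'$ are the Prym lattices of the \'etale double covers $\wt\Gamma\to\Gamma'$ and $\wt\Gamma\to\Gamma$. That of $C$ is the pullback of $H_1(\wt C,\Z)$ under the double cover $\wt\Gamma\to\wt C$, which is saturated because this cover is ramified. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:H3}
The group $H^3(X,\Z)$ is torsion-free. The map $i_*:H_1(\wt\Gamma,\Q)\to H_3(X,\Q)$ is surjective and vanishes on $H_1(A',\Q)$.
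\end{lemma}

\begin{proof}
Let $V=\P^2\bslash(C\cup N)$. The fibers of $\pi:Q_0\to\P^2$ are smooth quadrics, cones, and pairs of planes, so they have no odd cohomology. The quotient of $R^2\pi_*\Z$ by the relative hyperplane class is the extension by zero of a local system on $V$. Since $V$ is a smooth affine surface, $H^1_c$ of this local system vanishes. The Leray spectral sequence gives $H^3(Q_0,\Z)=0$. The exact sequence of the blow-up now shows that $H^3(X,\Z)\to H^3(E,\Z)$ is injective. This proves torsion-freeness and surjectivity.

The preimage $\wt V$ of $V$ in the double plane branched along $N$ is a rational surface, so $H^3(X|_V,\Q)=H^1(\wt V,\Q)(-1)$ has weight 4. Hence $H^3(X,\Q)$ restricts to zero on $X|_V$. It is therefore spanned by the Gysin images of $H^1$ of the desingularized boundary components. These are $E$, a divisor birational to $\wt C\times\P^2$, and a rational divisor over $N$. So $A'$ does not occur in $H^3(X,\Q)$, by Lemma~\ref{lem:prym}.
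\end{proof}

\begin{prop}\label{prop:even}
Every negligible cycle on $X\times X$ acts on $H^3(X,\Z)$ with even determinant.
\end{prop}

\begin{proof}
Specialize $(M,r)$ along a curve $B$ to $M=\mathrm{diag}(x_1,x_2,x_3)$ and $r=(x_1-x_2-x_3)/2$. Then
\[
4n=x_1^2+x_2^2+x_3^2-2(x_1x_2+x_1x_3+x_2x_3),
\]
and $q_0$ is generically similar to $\langle x_2x_3,x_1x_3,x_1x_2,n\rangle$. By \cite[\S3]{HPT}, the quaternion class $\alpha=(x_1/x_3,x_2/x_3)$ is nonzero and unramified on the function field of this quadric.

Let $\Sigma\subset\P^2$ consist of the three vertices of the triangle $x_1x_2x_3=0$ and the three points where the conic $n=0$ touches it. Away from $\Sigma$, the special cubic and conic are smooth and disjoint. There the derivation of \eqref{eq:local} applies to the whole family, with $n$ a unit along $c=0$. So the family of blow-ups $X$ extends to a family that is smooth along the part $U$ of the special fiber lying over $\P^2\bslash\Sigma$.

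Pass to a finite cover of $B$ over which the given cycle and all divisor classes are defined. After a further cover, choose a semistable model $\YY$, mapping to $\P^2$, which leaves $U$ unchanged. Let $Y_1$ be the closure of $U$. Then $Y_1\bslash U$ is the preimage of $\Sigma$, and the other components do not meet $U$. Since $Y_1$ is rationally connected, $\alpha\in\Br(Y_1)$ defines a class $\bar\alpha\in H^3(Y_1,\Z)$ of order 2.

We claim that $\alpha$ vanishes on the pullback of $Y_1$ to the henselization of $\P^2$ at any point of $\Sigma$. This pullback is regular, so it suffices to check the claim at its generic point. At a point of tangency, one of the ratios $x_i/x_j$ is a unit, hence a square, and $\alpha$ is already split on the base. At a vertex, $n$ is a unit, hence a square. The form is then similar to the norm form of $\alpha$, whose quadric splits $\alpha$.

It follows that $\bar\alpha$ restricts to zero on $Y_1\bslash U$, so it lifts to $H^3_c(U,\Z)$. Extension by zero gives a class on the special fiber of $\YY$ that satisfies the hypothesis of Lemma~\ref{lem:torsion}.
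\end{proof}

\section{Parity and the stable Torelli theorem}\label{sec:proof}

We now transfer Proposition~\ref{prop:even} from $H^3(X)$ to the middle cohomology of a smoothing of $Q_0$.

\begin{theorem}\label{thm:types}
A very general quadric surface bundle of admissible type is not $2$-decomposable.
\end{theorem}

\begin{proof}
Multiplying the rows and the corresponding columns of a matrix of basic type by suitable forms gives a matrix of the admissible type in question. The two bundles agree over the complement of a curve. By Lemma~\ref{lem:specialize}, it suffices to treat the basic types.

Take $q_0$ of the given basic type as in \S\ref{sec:double}, and a very general $q_1$ of the same type. Suppose that a negligible cycle $W$ acts by an odd integer $m$ on the transcendental cohomology of the geometric generic fiber of the pencil $q_0+tq_1$.

\smallskip\noindent\emph{The semistable model.}
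Put $t=s^2$ and blow up $\Gamma$ in the total space. The special fiber becomes the union of $X$ and the bundle of quadric threefolds
\[
y_1y_2+cz+(q_1|_\Gamma)\,s^2=0
\]
over $\Gamma$. The second component is smooth because $q_1|_\Gamma$ has simple zeros, and it meets $X$ transversally along $E$. Now pass to a finite cover over which $W$ is defined, with ramification index $k$ at the marked point, and resolve the $A_{k-1}$ singularities along $E$. The special fiber is a chain
\[
X=Y_0,\ Y_1,\ \dots,\ Y_k,
\]
with all double loci isomorphic to $E$. Here $Y_k$ is the bundle of quadric threefolds. For $0<j<k$, the component $Y_j$ is the bundle $p_j:\P(\OO\oplus N_{E/X})\to E$.

The complex of \S\ref{sec:corr} reduces to
\[
\partial:C_1=H_3(E,\Q)^k\longrightarrow C_0=\bigoplus_{j=0}^kH_3(Y_j,\Q).
\]
It sends a class on $Y_{j-1}\cap Y_j$ to its image in $Y_{j-1}$ minus its image in $Y_j$. Let $\delta:H_3(E,\Q)\to C_1$ be the diagonal map, and let $\pr$ denote the projection of $C_1$ or $C_0$ to its first summand. Then $\pr\circ\partial=i_*\circ\pr$.

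\smallskip\noindent\emph{A factorization of $\partial\delta$.}
We claim that
\begin{equation}\label{eq:factor}
\partial\circ\delta=\rho\circ i_*,\qquad\rho=(\mathrm{id},\rho_1,\dots,\rho_k):H_3(X,\Q)\to C_0,
\end{equation}
where each $\rho_j$ is induced by a correspondence supported on $E\times Y_j$. Let $x\in H_3(E,\Q)$. For $0<j<k$, the images of $x$ under the two sections of $p_j$ differ by
\[
\pm p_j^*\bigl(c_1(N_{E/X})\cap x\bigr)=\pm p_j^*\,i^*\,i_*x.
\]
So we may take $\rho_j=\pm p_j^*i^*$. For $j=k$, the Leray spectral sequence shows that intersecting with $E$ and projecting to $\Gamma$ is an isomorphism $H_3(Y_k,\Q)\to H_1(\Gamma,\Q)$. By Tsen's theorem there is a family of lines in the fibers of $Y_k$, parametrized by $\Gamma$. It induces the inverse isomorphism $\lambda$. The normal bundles of $E$ in $X$ and in $Y_k$ are dual, so we may take $\rho_k=\lambda\,p_*\,i^*$, where $p:E\to\Gamma$ is the projection. This proves \eqref{eq:factor}.

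\smallskip\noindent\emph{The congruence.}
Let $v_\bullet$ be the endomorphism given by Lemma~\ref{lem:chain}, and put
\[
u=\pr\circ v_1\circ\delta,\qquad w=\pr\circ v_0\circ\rho.
\]
The map $u$ is induced by a correspondence on $E$, so it is an endomorphism of $J(\wt\Gamma)$. The map $w$ is induced by a negligible cycle on $X\times X$: it is the sum of a diagonal entry of $v_0$ and of correspondences supported on $E\times X$. By \eqref{eq:factor},
\begin{equation}\label{eq:intertwine}
w\,i_*=\pr\,v_0\,\partial\,\delta=\pr\,\partial\,v_1\,\delta=i_*\,u.
\end{equation}

Let $x\in H_1(A',\Q)$. Then $i_*x=0$ by Lemma~\ref{lem:H3}, so $\delta x$ lies in $\ker\partial=H_1(C_\bullet)$. Therefore $v_1\delta x=m\,\delta x$, and $u$ acts on $A'$ by the odd integer $m$. By Lemma~\ref{lem:prym}, all eigenvalues of $u$ are odd integers. Since $i_*$ is surjective, \eqref{eq:intertwine} shows that the same holds for $w$. This contradicts Proposition~\ref{prop:even}.
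\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
By Propositions~\ref{prop:lattice} and \ref{prop:isogeny}, every correspondence acts on $H^4_\tr(Q)$ by an integer. So we must show that $Q$ is not 2-decomposable.

As $\beta\neq0$, the line bundle $\eta$ is nontrivial. By Lemma~\ref{lem:components} and Theorem~\ref{thm:types}, the component containing $(D,\eta)$ also contains the pair $(D',\eta')$ of a bundle $Q'$ that is not 2-decomposable. Join the two pairs by a curve $B$, with $0\in B$ corresponding to $(D',\eta')$. We may regard $Q$ as a bundle over the geometric generic point of $B$. After a finite cover, it is defined over $\C(B)$.

Let $\OO$ be the local ring of $\P^2\times B$ at the generic point of $\P^2\times\{0\}$. Diagonalize $q$ over its fraction field. After a further double cover ramified at $0$, we may take the coefficients to be units of $\OO$. Let $\bar q$ be the reduction of this form. Its discriminant is the class of an equation of $D'$. By purity, the Clifford invariant of $q$ extends over the complement of the family of discriminant curves in $\A^2\times B$, after shrinking $B$. Its residue along this smooth family of curves commutes with restriction to $0$. So the Clifford invariant of $\bar q$ is unramified on $\A^2\bslash D'$, with residue $\chi_{\eta'}$. By Lemma~\ref{lem:eta}, the form $\bar q$ and the generic form of $Q'$ have the same even Clifford algebra. Being of rank 4, they are similar.

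Extend $\EE^\vee$ to a coherent sheaf $\mathscr F$ on $\P^2\times B$ whose stalk over $\OO$ is dual to the lattice just chosen. The closure of $Q$ in $\mathrm{Proj}\,\Sym\mathscr F$ is a flat projective family over $B$. Its special fiber contains, as an open subscheme, the restriction of $Q'$ to the complement of a curve in $\P^2$. By Lemma~\ref{lem:specialize}, $Q$ is not 2-decomposable.
\end{proof}

The following is a version at the prime 2 of an argument of Voisin, see \cite[Appendix]{Shi} and \cite[\S3]{V26}.

\begin{prop}\label{prop:summand}
Let $X$ be a smooth projective rationally connected fourfold such that every negligible cycle acts on $H^4_\tr(X)$ by an even integer. Let $Y$ be a smooth projective variety with a dominant generically finite map $Y\times\P^a\dashrightarrow X\times\P^b$ of odd degree. Then the Hodge structure $H^4_\tr(X)\otimes\Z_{(2)}$ is a direct summand of $H^4_\tr(Y)\otimes\Z_{(2)}$. If $H^4_\tr(X)\neq0$, then $X$ is not stably birational to a variety of dimension at most $3$.
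\end{prop}

\begin{proof}
Resolve the map to a morphism $h:Z\to X\times\P^b$ of odd degree $e$. Over every field extension of $\C$, the maps $Z\to Y$ and $X\times\P^b\to X$ induce isomorphisms on $\mathrm{CH}_0$, with inverses given by correspondences. So $h^*$ and $h_*$ yield correspondences $G$ from $X$ to $Y$ and $G'$ from $Y$ to $X$ whose composite acts by $e$ on $\mathrm{CH}_0(X_{\C(X)})$. Applying this to the generic point of $X$ shows that $G'\circ G-e\Delta_X$ is negligible. The composite
\[
H^4_\tr(X)\xrightarrow{\ G'^*\ }H^4_\tr(Y)\xrightarrow{\ G^*\ }H^4_\tr(X)
\]
is therefore an odd integer. For the last statement, a smooth projective $Y$ stably birational to $X$ is rationally connected, and then $H^4_\tr(Y)=0$ if $\dim Y\leq3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pair $(D,\beta)$ determines the generic fiber of $Q\to\P^2$, so (1) implies (2). Clearly (2) implies (3), and (3) implies (4).

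Assume (4). By Theorem~\ref{thm:parity} and Propositions~\ref{prop:summand} and \ref{prop:lattice}, the Hodge structure $\ker\beta\otimes\Z_{(2)}$ is a direct summand of $\ker\beta'\otimes\Z_{(2)}$. The first has rank $2g(D)+1$, and the second has rank at most $2g(D')+1$. Hence the two are isomorphic, $D'$ has degree $2d$, and $T'$ has Picard number one. By Proposition~\ref{prop:isogeny} we may assume that $D'=D$, and the isomorphism is then multiplication by a rational number. Both lattices have index at most 2 in $H^2_\tr(T)\otimes\Z_{(2)}$, whose rank exceeds one. So this number is a unit at 2. Thus $\ker\beta=\ker\beta'$ and $\beta=\beta'$.
\end{proof}

A very general $D$ has no automorphisms. So the $2^{2g+1}-1$ anisotropic, locally isotropic forms that \cite[\S6]{APS} attaches to $D$ define fourfolds no two of which are stably birational.

\section{Applications to Fano fourfolds}\label{sec:fano}

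\begin{theorem}\label{thm:three}
Let $X$ be a very general intersection of three quadrics in $\P^7$. Every smooth complete intersection $X'$ of three quadrics in $\P^7$ that is stably birational to $X$ is isomorphic to $X$. Moreover, $X$ is not stably birational to a variety of dimension at most $3$.
\end{theorem}

\begin{proof}
We recall some facts from \cite[Chs.~I and VI]{Bea77}. If the discriminant octic $D$ of the net of quadrics is smooth, the cokernel of the net is a theta characteristic $\eta$ without sections, and $(D,\eta)$ determines the net. A general octic occurs in this way. Quadric reduction of the net along a line of $X$ gives a quadric surface bundle $Q$, birational to $X$, with the same $D$ and $\eta$. For very general $X$, its Clifford class is nonzero by Lemma~\ref{lem:eta}.

Theorem~\ref{thm:parity} and Proposition~\ref{prop:summand} give the second statement. They also show that $H^4_\tr(X')$ has rank at least $2g+1=43=b_4(X')-1$. The square of the hyperplane class is indivisible by the Lefschetz theorem, so every surface in $X'$ has degree divisible by 8. A quadric of rank at most 6 in the net of $X'$ would contain a $\P^4$, and this would cut $X'$ in a surface of degree 4. So there is no such quadric. As $X'$ is smooth, its discriminant $D'$ is then smooth. Theorem~\ref{thm:main} and Lemma~\ref{lem:eta} give $(D,\eta)\cong(D',\eta')$, and hence $X\cong X'$.
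\end{proof}

\begin{theorem}\label{thm:fano}
Let $X$ be a very general hypersurface of degree $4$ or $5$ in $\P^5$, or a double cover of $\P^4$ branched along a very general hypersurface of degree $4$, $6$, or $8$. Then $X$ has no integral cohomological decomposition of the diagonal, and is not stably birational to a variety of dimension at most $3$.
\end{theorem}

\begin{proof}
Specialize a hypersurface of degree $e$ to a very general one of multiplicity $e-2$ along a plane. Projection from the plane gives a very general quadric surface bundle of type $(e-2,e-2,e-2,e)$. For a double cover, specialize the branch hypersurface of degree $e$ to a very general one of multiplicity $e-2$ along a line. Projection from the line gives a very general bundle of type $(0,e-2,e-2,e)$. All these types are admissible.

In each case, the complement of the center of projection in the special fiber is the complement, in the quadric surface bundle, of a smooth conic bundle over $\P^2$. By Lemma~\ref{lem:specialize} and Theorem~\ref{thm:types}, $X$ is not 2-decomposable. In particular, it has no cohomological decomposition of the diagonal. In each of these families $h^{3,1}\neq0$ and the monodromy group is Zariski dense in the orthogonal group of the primitive cohomology, cf.\ \cite[\S4.4]{WeilII}. So every Hodge endomorphism of $H^4_\tr(X)$ is an integer, and Proposition~\ref{prop:summand} applies.
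\end{proof}

\begin{thebibliography}{99}

\bibitem{APS} A.~Auel, R.~Parimala, and V.~Suresh, \emph{Quadric surface bundles over surfaces}, Doc. Math., Extra Vol. Merkurjev (2015), 31--70.

\bibitem{Bea77} A.~Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 309--391.

\bibitem{Bea86} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math., vol.~1194, Springer, 1986, 8--18.

\bibitem{BKK} G.~Bini, G.~Kapustka, and M.~Kapustka, \emph{Symmetric locally free resolutions and rationality problems}, Commun. Contemp. Math. \textbf{25} (2023).

\bibitem{CDK} E.~Cattani, P.~Deligne, and A.~Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. \textbf{8} (1995), 483--506.

\bibitem{Cle} C.~H.~Clemens, \emph{Degeneration of K\"ahler manifolds}, Duke Math. J. \textbf{44} (1977), 215--290.

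\bibitem{CM} A.~Conte and J.~P.~Murre, \emph{The Hodge conjecture for fourfolds admitting a covering by rational curves}, Math. Ann. \textbf{238} (1978), 79--88.

\bibitem{Del} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem{WeilII} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{Don} R.~Donagi, \emph{Generic Torelli for projective hypersurfaces}, Compositio Math. \textbf{50} (1983), 325--353.

\bibitem{Gue} J.~Gu\'er\'e, \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.

\bibitem{HPT} B.~Hassett, A.~Pirutka, and Yu.~Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

\bibitem{HPT3} B.~Hassett, A.~Pirutka, and Yu.~Tschinkel, \emph{Intersections of three quadrics in $\P^7$}, Surveys in Differential Geometry, vol.~22, International Press, 2018, 259--274.

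\bibitem{HVV} B.~Hassett, A.~V\'arilly-Alvarado, and P.~Varilly, \emph{Transcendental obstructions to weak approximation on general K3 surfaces}, Adv. Math. \textbf{228} (2011), 1377--1404.

\bibitem{IOOV} C.~Ingalls, A.~Obus, E.~Ozman, and B.~Viray, \emph{Unramified Brauer classes on cyclic covers of the projective plane}, Progr. Math., vol.~320, Birkh\"auser, 2017, 115--153.

\bibitem{Las} Y.~Laszlo, \emph{Th\'eor\`eme de Torelli g\'en\'erique pour les intersections compl\`etes de trois quadriques de dimension paire}, Invent. Math. \textbf{98} (1989), 247--264.

\bibitem{MN} V.~O.~Marcucci and J.~C.~Naranjo, \emph{Prym varieties of double coverings of elliptic curves}, Int. Math. Res. Not. (2014), no.~6, 1689--1698.

\bibitem{Ott} J.~C.~Ottem, \emph{A remark on cohomological and Chow decompositions of the diagonal}, arXiv:2611.31152.

\bibitem{Sai} T.~Saito, \emph{Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu \textbf{2} (2003), 583--634.

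\bibitem{Sch} S.~Schreieder, \emph{Quadric surface bundles over surfaces and stable rationality}, Algebra Number Theory \textbf{12} (2018), 479--490.

\bibitem{Shi} E.~Shinder, \emph{Variation of stable birational types of hypersurfaces}, with an appendix by C.~Voisin, arXiv:1903.02111.

\bibitem{Sin} S.~K.~Singh, \emph{Rationality of cubic fourfolds containing a plane}, arXiv:2611.39155.

\bibitem{Ste} J.~Steenbrink, \emph{Intersection form for quasi-homogeneous singularities}, Compositio Math. \textbf{34} (1977), 211--223.

\bibitem{V86} C.~Voisin, \emph{Th\'eor\`eme de Torelli pour les cubiques de $\P^5$}, Invent. Math. \textbf{86} (1986), 577--601.

\bibitem{V15} C.~Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\bibitem{V26} C.~Voisin, \emph{On the stable birational type of Fano threefolds}, arXiv:2611.14417.

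\end{thebibliography}

\end{document}
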